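\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{notation}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[Degrees of generators]{Degrees of generators in the cohomology of $p$--groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a finite $p$--group has a faithful complex representation of dimension $n$, then its mod $p$ cohomology ring is generated in degrees $O(n\log^4 n)$, uniformly in $p$. For every $p$ we give examples needing generators in degrees of order $n\log n$. Thus the exponent of growth is $1$, but there is no linear bound. The same holds for Chow rings, and for the invariants of permutation $p$--groups.
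\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, and write $H^*(BG)$ for the mod $p$ cohomology ring of a finite group $G$. This ring is finitely generated, and anyone who sets out to compute it needs to know how far to look for generators. In this paper we determine how far, up to logarithmic factors, when the group is a $p$--group and its size is measured by the dimension of a faithful representation.

\begin{defn} Let $\beta(G)$ be the least $d$ such that $H^*(BG)$ is generated as an algebra in degrees at most $d$. Let $\beta_p(n)$ be the maximum of $\beta(P)$ over all finite $p$--groups $P$ having a faithful complex representation of dimension $n$.
\end{defn}

The first general bounds came from Symonds' proof \cite{symonds} of Benson's Regularity Conjecture \cite{benson}. Symonds showed that $\beta(G)\leq n^2$ if $G$ has a faithful representation of dimension $n\geq 2$, and Totaro proved a similar bound for Chow rings \cite[Chapter 5]{totaro}. For arbitrary finite groups quadratic growth cannot be avoided: see Remark \ref{alternating rem}.

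For $p$--groups one can do better. Totaro \cite[Chapter 7]{totaro} builds systems of parameters for iterated wreath products, one factor $\Z/p$ at a time. Each step multiplies the sum of the degrees by a constant greater than $p$, so the resulting bounds have order $n^{\alpha}$, with $\alpha>1$ depending on $p$. When $p=2$ the constant is $3$, and $\alpha=\log_2 3$. These are the best previous bounds known to us. They leave open the exponent of growth of $\beta_p(n)$, and in particular whether there is a linear bound, like the one that Kuhn \cite{kuhn} conjectured for the nilpotence degree. We settle both questions.

\subsection{The growth of $\beta_p(n)$}

\begin{notation} We write $\lambda(n)=\lceil \log_2 n\rceil$. The letter $E$ always stands for an elementary abelian $p$--group, and $k$ is an algebraic closure of $\F_p$.
\end{notation}

\begin{thm} \label{upper thm} If a finite $p$--group $P$ has a faithful complex representation of dimension $n\geq 2$, then $\beta(P)\leq 40\,n\,\lambda(n)^4$.
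\end{thm}

\begin{thm} \label{lower thm} For all $p$ and all $r\geq 1$, there is a finite $p$--group $P$ with a faithful complex representation of dimension $p^r+p$ such that
$$\beta(P)\geq 2(p-1)\,r\,p^{r-1}+2.$$
\end{thm}

Since $\beta_p(n)$ is nondecreasing in $n$, these combine as follows.

\begin{cor} For each $p$ there is a constant $c_p>0$ such that, for all $n\geq 2p$,
$$c_p\, n\log n\leq \beta_p(n)\leq 40\,n\,\lambda(n)^4.$$
In particular $\beta_p(n)=n^{1+o(1)}$, while $\beta_p(n)/n\ra\infty$.
\end{cor}

\begin{ex} With $p=2$ and $r=3$, we get a $2$--subgroup of $U(10)$ whose cohomology needs a generator in degree at least $26$. The Chern classes of the given representation stop in degree $20$.
\end{ex}

\begin{rem} We do not determine the correct power of $\log n$. We have also made no effort with constants, so Theorem \ref{upper thm} improves on the earlier bounds only when $n$ is large.
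\end{rem}

\subsection{Chow rings and permutation invariants}

Let $CH^*(BG)$ be the mod $p$ Chow ring of the classifying space of $G$ over $\C$, graded by codimension.

\begin{thm} \label{chow thm} Theorems \ref{upper thm} and \ref{lower thm} hold for $CH^*(BP)$, with both bounds divided by $2$.
\end{thm}

G\"obel \cite{gobel} showed that the invariants of a permutation group on $n\geq 3$ letters are generated in degrees at most $\binom n2$. For $p$--groups we have the following.

\begin{thm} \label{perm thm} If $U$ is a $p$--subgroup of $\Sigma_n$, with $n\geq 2$, then $\F_p[x_1,\dots,x_n]^U$ is generated in degrees at most $20\,n\,\lambda(n)^4$. When $n=p^r+p$ with $r\geq 1$, there is such a $U$ for which a generator of degree $(p-1)rp^{r-1}+1$ is needed.
\end{thm}

\subsection{The method}

Our strategy resembles the one Kuhn \cite{kuhn} used to bound nilpotence. Symonds' vanishing theorem, shifted along a sequence of cohomology classes, bounds the top degree of a module of indecomposables \cite[\S 2.8]{kuhn}. For a $p$--group, the degrees of these classes are then controlled through the Sylow subgroups of the symmetric groups, and what remains is a problem in modular invariant theory \cite[\S\S 3.4--3.5]{kuhn}. One step also resembles his way of sorting the factors of a total Chern class by the power of $p$ dividing their multiplicities \cite[\S 3.3]{kuhn}.

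For nilpotence, the classes only have to be parameters on the center. For generators, they must be parameters on every elementary abelian subgroup, and this calls for two new ingredients. First, we show that the parameters need not be homogeneous. It therefore suffices to know the \emph{dimension} of the locus where all invariants of low degree vanish. Second, we estimate this dimension directly, to within a factor $O(\log^3 n)$, without constructing any parameters.

Inhomogeneous parameters are treated in \S\ref{reg section}. In \S\ref{p group section} all of the theorems are reduced to two statements about permutation invariants, and these are proved in \S\ref{inv section}.

\section{Regularity revisited} \label{reg section}

The proof of Theorem \ref{upper thm} has the following steps.
\begin{itemize}
\item $\beta(G)$ is controlled by the sum of the degrees of any family of classes, homogeneous or not, with an isolated zero at the origin. See Proposition \ref{beta prop}.
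\item For a $p$--group, such a family can be lifted from the polynomial invariants of Sylow subgroups of symmetric groups. See Proposition \ref{family prop}.
\item On $n=p^r$ letters, the invariants of degrees $1,\dots,d$ cut out a set of dimension at most $9\lambda(n)^3n/d$. See Theorem \ref{dim thm}.
\end{itemize}
This section takes care of the first step.

\subsection{Known results}

Extending scalars from $\F_p$ to $k$ does not change the degrees of generators. The quotient of $H^*(BE;k)$ by its nilradical is, naturally in $E$, the ring of polynomial functions on the vector space $E_k=E\otimes k$. Thus a class in $H^*(BG;k)$ defines a function on $E_k$ for each $E<G$.

We write $H^{s,t}_{\m}$ for the $s$th local cohomology in internal degree $t$. If $G$ is finite, and $c_1,\dots,c_n$ are the Chern classes of a faithful representation, the following hold.
\begin{enumerate}
\item[(A)] $H^*(BG;k)/(c_1,\dots,c_n)$ vanishes in large degrees. This is Venkov's theorem; see \cite{quillen}.
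\item[(B)] A class that defines the zero function on every $E_k$ is nilpotent \cite{quillen}.
\item[(C)] $H^{s,t}_{\m}(H^*(BG;k))=0$ when $s+t>0$ \cite{symonds}.
\end{enumerate}
In (C), $\m$ is the ideal of positive degree elements. By (A), it can be replaced by any ideal generated by the $c_i$ and finitely many other homogeneous classes of positive even degree, since all of these ideals have the same radical.

\subsection{Inhomogeneous parameters}

The \emph{degree} of an inhomogeneous element will mean the largest degree of one of its components. The homogeneous case of the next lemma is the usual way of passing from regularity to degree bounds; see \cite[\S 5]{benson} and \cite{symonds inv}.

\begin{lem} \label{inhomog lem} Let $R$ be a finitely generated commutative graded $k$--algebra, with $R=k\oplus\m$ and $\m$ in positive degrees. Let $M$ be a graded $R$--module with $H^{s,t}_{\m}(M)=0$ for $s+t>0$. Suppose that $f_1,\dots,f_N\in\m$ have degrees at most $d_1,\dots,d_N$, where each $d_i\geq 1$, and that $\m$ is an isolated point of $\operatorname{Spec}R/(f_1,\dots,f_N)$. Then $M/\m M$ vanishes in degrees above $D=\sum_i(d_i-1)$.
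\end{lem}

\begin{proof} Let $\check C$ be the stable Koszul complex of $M$ on a finite set of homogeneous generators of $\m$. It is a complex of graded modules with $\check C^0=M$, and it computes $H^{*,*}_{\m}(M)$. Let $K$ be the Koszul complex on $f_1,\dots,f_N$, with basis elements $e_I$ in cohomological degree $-|I|$, and let $L=K\otimes_R\check C$. There is an evident chain map
$$\epsilon: L\ra K\otimes_R M\ra M/\m M.$$

We first check that $\epsilon$ is onto on $H^0$. By hypothesis $R/(f_1,\dots,f_N)=R'\times R''$, where $\m$ is nilpotent in $R'$ and generates the unit ideal of $R''$. Each cohomology module of $K\otimes_RM$ is a module over this ring, so it is the sum of an $\m$--torsion module and a module with no local cohomology. The spectral sequence
$$H^s_{\m}(H^j(K\otimes_RM))\Rightarrow H^{s+j}(L)$$
thus identifies $H^0(L)$ with the summand $R'\otimes_RM$ of $M/(f_1,\dots,f_N)M$. This summand maps onto $M/\m M$.

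Now put $d_I=\sum_{i\in I}d_i$. For $c\in\check C$ of internal degree $u$, give $e_I\otimes c$ the weight $d_I+u$. The differential does not raise weight, so the elements of weight at most $t$ span a subcomplex $L_t$, and $L$ is the union of these. Filtering by $|I|$, we see that $H^0(L_t/L_{t-1})$ is built from subquotients of the groups $H^{|I|,\,t-d_I}_{\m}(M)$. These are zero when $t>D$, because
$$|I|+t-d_I\geq t-D>0.$$
Hence $H^0(L/L_D)=0$, and $H^0(L_D)\ra H^0(L)$ is onto. As $\epsilon$ sends $L_D$ into degrees at most $D$, the lemma follows.
\end{proof}

Note that $M$ was not assumed to be finitely generated.

\begin{defn} Let $G$ be a compact Lie group. A finite family in $\bigoplus_{j>0}H^{2j}(BG;k)$ is \emph{isolating} if, for every $E<G$, the origin is an isolated point of its set of common zeros in $E_k$. Its \emph{total degree} is the sum of the degrees of its nonzero members.
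\end{defn}

\begin{prop} \label{beta prop} If a finite group $G$ has a faithful representation of dimension $n$ and an isolating family of total degree $D$, then $\beta(G)\leq\max\{2n,D\}$.
\end{prop}

\begin{proof} Let $M=H^*(BG;k)$. Let $R\subseteq M$ be the subalgebra generated by $c_1,\dots,c_n$ and the homogeneous components of the members of the family.

By (A), applied to $E$, each map $E_k\ra\operatorname{Spec}R$ is finite, and only the origin lies over $\m$. By (B), these maps are jointly surjective. The common zeros of the family in $E_k\setminus\{0\}$ form a closed subset of $E_k$. So the common zeros in $\operatorname{Spec}R\setminus\{\m\}$ form a closed subset of $\operatorname{Spec}R$, which says that $\m$ is an isolated zero.

By (C), Lemma \ref{inhomog lem} applies, and $M$ is generated as an $R$--module in degrees at most $D$. The algebra $R$ is generated in degrees at most $\max\{2n,D\}$.
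\end{proof}

\begin{rem} For groups of small rank this is already useful. If $G$ has $p$--rank $s\geq 1$, then $s$ general linear combinations of $c_1,\dots,c_n$ have finitely many common zeros in each $E_k$. Thus $\beta(G)\leq 2ns$. The difficulty in Theorem \ref{upper thm} is that $s$ can be as large as $n$.
\end{rem}

\section{Bounds for finite $p$--groups} \label{p group section}

We now reduce the theorems of the introduction to invariant theory.

\subsection{Lifting permutation invariants}

Let $U<\Sigma_n$, and let $T=(S^1)^n$, so that $H^*(BT)=\F_p[x_1,\dots,x_n]=\F_p[x]$. Degrees of polynomials will be the usual ones; they double on passing to cohomology. Over any commutative ring, the $U$--invariant polynomials have as a basis the orbit sums of monomials. The next lemma is well known.

\begin{lem} \label{lift lem} Restriction maps $H^*(B(T\rtimes U))$ onto $\F_p[x]^U$.
\end{lem}

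\begin{proof} Let $U_a$ be the stabilizer of a monomial $x^a$. For each $j\geq 1$, the coordinate lines with $a_i\geq j$ span a representation of $T\rtimes U_a$. The product of the top Chern classes of these representations restricts to $x^a$. By the double coset formula, the transfer of this product to $T\rtimes U$ restricts to the orbit sum of $x^a$.
\end{proof}

Let $A=(\Z/p^2)^n<T$, and let $P(U)=A\rtimes U$. This finite group has a faithful representation of dimension $n$, and it is a $p$--group if $U$ is.

\begin{prop} \label{compare prop} {\bf (a)} $\F_p[x]^U$ is generated in degrees at most $\beta(P(U))/2$.

\noindent{\bf (b)} If $\C[x]^U$ has an indecomposable element of degree $d$, then so does $\F_p[x]^U$.
\end{prop}

\begin{proof} The quotient of $H^*(BA)$ by its nilradical is $\F_p[x]$. So restriction gives a ring homomorphism $H^*(BP(U))\ra\F_p[x]^U$, which is onto by the lemma. This proves (a).

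The indecomposables of $\Z[x]^U$ in degree $d$ form a finitely generated abelian group. Because of the basis of orbit sums, tensoring this group with a field gives the indecomposables over that field. If it has positive rank, it is nonzero mod $p$. This proves (b).
\end{proof}

\begin{rem} \label{alternating rem} If $U$ is the alternating group and $n\geq 3$, the Vandermonde determinant is indecomposable in $\C[x]^U$. Thus $\beta(P(U))\geq n(n-1)$, and Theorem \ref{upper thm} fails for general finite groups. Compare \cite[Chapter 5]{totaro}.
\end{rem}

\subsection{Sylow subgroups of symmetric groups} \label{sylow section}

Consider the rooted tree of height $r$ in which every vertex other than a leaf has $p$ children, arranged in a cyclic order. Let $W(r)$ be its group of automorphisms preserving these cyclic orders. Acting on the $p^r$ leaves, $W(r)$ is a $p$--Sylow subgroup of $\Sigma_{p^r}$.

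We identify a vertex with the set of leaves below it, and call this set a \emph{block}. It has \emph{level} $\ell$ if it has $p^{\ell}$ elements. For a block $B$ of level less than $r$, let $B^+$ be its parent, and let $\sigma B$ be the next child of $B^+$ in the cyclic order. The action of $W(r)$ on blocks commutes with $\sigma$.

Let $\Gamma(r)=(S^1)^{p^r}\rtimes W(r)$. For $r\geq 1$ we have
$$W(r)\simeq(\Z/p)^{p^{r-1}}\rtimes W(r-1)<\Gamma(r-1).$$
So there is a homomorphism $\pi:\Gamma(r)\ra\Gamma(r-1)$ whose kernel is the torus.

\begin{defn} Let $\mu(r)$ be the least total degree of a finite family in $k[x_1,\dots,x_{p^r}]^{W(r)}$ whose members have no constant term and have only finitely many common zeros.
\end{defn}

For example, $\mu(0)=1$.

\begin{prop} \label{family prop} $\Gamma(r)$ has an isolating family $\FF(r)$ of total degree at most $2(\mu(0)+\dots+\mu(r))$.
\end{prop}

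\begin{proof} Take a family of invariants realizing $\mu(r)$. Lift it to $H^*(B\Gamma(r);k)$ by applying Lemma \ref{lift lem} to each homogeneous component. Let $\FF(r)$ consist of these lifts, together with $\pi^*\FF(r-1)$ if $r\geq 1$.

Let $E<\Gamma(r)$, and let $E'$ be its intersection with the torus. If $r=0$, then $E=E'$. Otherwise the linear map $E_k\ra\pi(E)_k$ has kernel $E'_k$. By induction, the common zeros of $\pi^*\FF(r-1)$ in some neighborhood of the origin of $E_k$ all lie in $E'_k$.

The classes $x_i$ restrict on $E'_k$ to a spanning set of linear forms when $p$ is odd, and to the squares of such a set when $p=2$. So they define an injection $E'_k\ra k^{p^r}$. Hence the lifted invariants have finitely many common zeros in $E'_k$, and the origin is an isolated zero of $\FF(r)$.
\end{proof}

\subsection{Reduction to invariant theory}

We are led to the following problem.

\begin{prob} Bound $\mu(r)$ from above, and find a permutation representation of $W(r)$ with an indecomposable complex invariant of large degree.
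\end{prob}

Here are the answers, which are proved in \S\ref{inv section}.

\begin{thm} \label{mu thm} If $n=p^r\geq 2$, then $\mu(r)\leq 10\,n\,\lambda(n)^4$.
\end{thm}

\begin{thm} \label{indec thm} For $r\geq 1$, there is a faithful action of $W(r)$ on $p^r+p$ letters whose ring of complex polynomial invariants has an indecomposable element of degree $(p-1)rp^{r-1}+1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{upper thm}] Split the faithful representation into irreducibles $\rho_i$, of dimensions $p^{r_i}$. An irreducible representation of a $p$--group is induced from a one dimensional one. So, by Sylow's theorem, we can view $\rho_i$ as a homomorphism $P\ra\Gamma(r_i)$.

For each $E<P$, the linear map $E_k\ra\prod_i\rho_i(E)_k$ is injective. Thus the union of the families $\rho_i^*\FF(r_i)$ is isolating. By Proposition \ref{family prop} and Theorem \ref{mu thm}, its total degree is at most
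$$\sum_i 20\,\lambda(n)^4\,(1+p+\dots+p^{r_i})\leq 40\,n\,\lambda(n)^4.$$
Now apply Proposition \ref{beta prop}.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{lower thm} and \ref{perm thm}] Let $U$ be the permutation group of Theorem \ref{indec thm}. Proposition \ref{compare prop}(b) gives the lower bound in Theorem \ref{perm thm}. Part (a) then gives Theorem \ref{lower thm}, with $P=P(U)$. The upper bound in Theorem \ref{perm thm} follows from part (a) and Theorem \ref{upper thm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chow thm}] Statements (A), (B) and (C) hold for $CH^*(BG)\otimes k$, with local cohomology taken with respect to the Chern classes. Statements (A) and (C) are theorems of Totaro \cite[Chapters 5 and 6]{totaro}, and (B) is due to Yagita; see \cite[Chapter 8]{totaro}. As Lemma \ref{inhomog lem} does not need finite generation, Proposition \ref{beta prop} holds for Chow rings, with $n$ in place of $2n$.

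Now replace $S^1$ by $\C^{\times}$. The mod $p$ Chow rings of $BT$ and $BA$ are both $\F_p[x]$, with each $x_i$ in degree $1$, and $CH^*(BE)\otimes k$ is the ring of polynomial functions on $E_k$. Beyond this, the arguments of this section used only Chern classes, transfers, and the double coset formula, all of which are available \cite[Chapter 2]{totaro}. They therefore apply, with degrees no longer doubled.
\end{proof}

\section{Results in invariant theory} \label{inv section}

In this section $r\geq 1$, $n=p^r$, $\lambda=\lambda(n)$ and $W=W(r)$. We let $e_i$ denote the $i$th elementary symmetric function.

\subsection{Vectors with vanishing symmetric functions}

If many symmetric functions of a list of vectors vanish, then the vectors span a small space. The proof sorts the vectors by multiplicity (cf.\ \cite[\S 3.3]{kuhn}). It then separates one point from the rest by a product of linear factors, a standard device for bounding the regularity of sets of points; compare \cite{nagel trok}.

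\begin{lem} \label{rank lem} Let $v_1,\dots,v_N$ be vectors in a finite dimensional space $V$ over a field of characteristic $p$, and let $\delta>0$ be a real number. Suppose that
$$e_i(f(v_1),\dots,f(v_N))=0$$
for all $i\geq 1$ and all polynomials $f$ on $V$ with $f(0)=0$ and $i\deg f\leq\delta$. Then the span of the vectors has dimension at most $2N/\delta$.
\end{lem}

\begin{proof} We use induction on $N$, the case $N=0$ being trivial. Zero vectors can be dropped, so assume there are none. Let $m_v$ be the multiplicity of $v$ in the list, and let $q$ be the largest power of $p$ dividing every $m_v$. Let $X$ be the nonempty set of those $v$ for which $m_v/q$ is prime to $p$. For any $f$,
$$\prod_{j=1}^N(1+tf(v_j))=\prod_v(1+t^qf(v)^q)^{m_v/q},$$
and the coefficient of $t^q$ is the $q$th power of $\sum_{v\in X}(m_v/q)f(v)$. The hypothesis with $i=q$ therefore gives the following.
\begin{itemize}
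\item[$(*)$] If $f(0)=0$ and $f$ is nonzero at exactly one point of $X$, then $q\deg f>\delta$.
\end{itemize}

Let $V'$ be the span of $X$. Choose a maximal collection $X_1,\dots,X_h$ of disjoint subsets of $X$, each of which is a basis of $V'$. Then $h\geq 1$ and $h\dim V'\leq|X|$. The remaining points of $X$ do not span $V'$, so some $u\in X_1$ lies outside their span.

We now choose polynomials of degree $1$, none of which vanishes at $u$. One linear form vanishes on the remaining points, and another vanishes on $X_1\setminus\{u\}$. For each $j$ with $2\leq j\leq h$, pick $b\in X_j$ occurring in the expansion of $u$ in the basis $X_j$. The coordinate function of $b$ vanishes on $X_j\setminus\{b\}$. Since $b\neq u$, there is also an affine function vanishing at $b$ and not at $u$.

The product of these $2h$ factors vanishes at $0$ and on $X\setminus\{u\}$, but not at $u$. By $(*)$ we have $2hq>\delta$, and so
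$$\dim V'\leq|X|/h\leq 2q|X|/\delta.$$
The images of the $v_j$ in $V/V'$ again satisfy the hypothesis, and at least $q|X|$ of them are zero. By induction they span a space of dimension at most $2(N-q|X|)/\delta$. Adding the two estimates finishes the proof.
\end{proof}

\subsection{The zeros of the invariants of low degree}

\begin{defn} Let $Z(d)\subseteq k^n$ be the set of common zeros of the homogeneous $W$--invariants of degrees $1,\dots,d$, and let $z(d)$ be its dimension.
\end{defn}

Thus $z(0)=n$. The elementary symmetric functions show that $z(d)=0$ for $d\geq n$.

\begin{thm} \label{dim thm} For all $d\geq 1$, $z(d)\leq 9\lambda^3n/d$.
\end{thm}

\begin{ex} This is sharp apart from the factor $9\lambda^3$. Let $N<W$ be the subgroup stabilizing each block of level $\ell$. A monomial of positive degree less than $p^{\ell}$ is not fixed by $N$, so its $N$--orbit sum vanishes at every point fixed by $N$. These points form a subspace of dimension $n/p^{\ell}$. Hence $z(p^{\ell}-1)\geq n/p^{\ell}$. This is the invariant theoretic form of Kuhn's calculation for $W(r)$ in \cite[\S 3.4]{kuhn}.
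\end{ex}

To prove the theorem we pass from single leaves to the set of all leaves by repeated doubling. For $0\leq\ell<r$ and $1\leq w\leq p$, a \emph{window of type $(\ell,w)$} is a set
$$B\cup\sigma B\cup\dots\cup\sigma^{w-1}B,$$
where $B$ is a block of level $\ell$.

Fix an extension field $\K$ of $k$, and a point $a=(a_1,\dots,a_n)$ of $Z(d)$ with coordinates in $\K$. If $k\subseteq F\subseteq\K$ and $S$ is a set of leaves, let $\tau_F(S)$ be the transcendence degree of $F(a_i : i\in S)$ over $F$.

\begin{lem} \label{halving lem} Let $d\geq 4$. Suppose that $\tau_F(S)\leq 2\lambda$ for all windows $S$ of type $(\ell,w)$. Then there is a field $F'$ with $F\subseteq F'\subseteq\K$, of transcendence degree at most $4\lambda^2n/d$ over $F$, such that $\tau_{F'}(S)\leq\lambda$ for all of these windows.
\end{lem}

\begin{proof} For a block $B$ of level $\ell$, list the functions $e_1,\dots,e_{p^{\ell}}$ of the variables in $B$, then those of the variables in $\sigma B$, and so on up to $\sigma^{w-1}B$. Let $v_B(x)$ be the vector of all monomials of degrees $1,\dots,\lambda$ in the members of this list, in an order independent of $B$. Its entries are polynomials in $x$ with no constant term, of degree at most $\lambda p^{\ell}$. Since $W$ commutes with $\sigma$, it permutes the vectors $v_B(x)$.

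Let $f$ be a polynomial over $\K$ with $f(0)=0$, and let $i\geq 1$. The $i$th elementary symmetric function of the $n/p^{\ell}$ polynomials $f(v_B(x))$ lies in $\K[x]^W=\K\otimes_k k[x]^W$. It has no constant term, and its degree is at most $i\lambda p^{\ell}\deg f$. So it vanishes at $a$ whenever $i\deg f\leq d/(\lambda p^{\ell})$.

By Lemma \ref{rank lem}, the span of the vectors $v_B(a)$ over $\K$ has dimension
$$h\leq 2\cdot\frac{n}{p^{\ell}}\cdot\frac{\lambda p^{\ell}}{d}=\frac{2\lambda n}{d}\leq\lambda 2^{\lambda-1}.$$
Choose a basis $v_{B_1}(a),\dots,v_{B_h}(a)$ of this span. Form $F'$ by adjoining to $F$ the coordinates of $a$ in the $h$ corresponding windows. The transcendence degree of $F'$ over $F$ is at most $2\lambda h\leq 4\lambda^2n/d$.

For any $B$, write $v_B(a)=\sum_j\gamma_jv_{B_j}(a)$ with $\gamma_j\in\K$. The entries of each $v_{B_j}(a)$ lie in $F'$. Thus the entries of $v_B(a)$ lie in the $F'$--span of $\gamma_1,\dots,\gamma_h$, and at most $h$ of them are linearly independent over $F'$.

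Suppose that the window $S$ starting at $B$ had $\tau_{F'}(S)>\lambda$. The coordinates in a block are algebraic over their elementary symmetric functions. So some $\lambda+1$ members of our list would have values $y_0,\dots,y_{\lambda}$ that are algebraically independent over $F'$. Consider the nonconstant monomials in these values that have degree at most $\lambda$ and are squarefree in $y_1,\dots,y_{\lambda}$. They are entries of $v_B(a)$, they are linearly independent over $F'$, and their number is
$$\sum_{j=0}^{\lambda}\binom{\lambda}{j}(\lambda-j+1)-1=\lambda 2^{\lambda-1}+2^{\lambda}-1>h.$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim thm}] The bound is trivial if $d<4$ or $d\geq n$, so assume $4\leq d<n$. Let $a$ be the generic point of a component of $Z(d)$. We must bound the transcendence degree of $k(a)$ over $k$.

Start with $F=k$ and the windows of type $(0,1)$. These are the single leaves, and they have $\tau_F\leq 1\leq\lambda$. Now run through the levels $\ell=0,\dots,r-1$ in order, and at each level through the types
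$$(\ell,\min\{2^j,p\}),\qquad j=1,\dots,\lceil\log_2p\rceil.$$
The windows of type $(\ell,p)$ are just the blocks of level $\ell+1$. So at every stage each window is the union of two windows from the previous stage. If those have $\tau_F\leq\lambda$, the new ones have $\tau_F\leq 2\lambda$, and Lemma \ref{halving lem} lets us enlarge $F$ to restore the bound $\lambda$.

There are $r\lceil\log_2p\rceil\leq 2\lambda$ stages, and the last window is the set of all leaves. Thus $k(a)$ has transcendence degree at most
\[
2\lambda\cdot\frac{4\lambda^2n}{d}+\lambda\leq\frac{9\lambda^3n}{d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mu thm}] We choose invariants $f_1,\dots,f_n$ without constant term so that, for each $j$, the common zeros of $f_1,\dots,f_j$ have dimension at most $n-j$.

Suppose that $f_1,\dots,f_j$ have been chosen, with $0\leq j<n$. Let $d_{j+1}$ be the least $d$ such that $z(d)<n-j$. No component of dimension $n-j$ of their zero set is contained in $Z(d_{j+1})$. Since $k$ is infinite, some linear combination $f_{j+1}$ of homogeneous invariants of degrees $1,\dots,d_{j+1}$ vanishes identically on none of these components. This completes the inductive step.

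Since $z$ is nonincreasing, $d_{j+1}>d$ exactly when $n-j\leq z(d)$, and this happens for $z(d)$ values of $j$. Therefore
$$\mu(r)\leq\sum_{j=1}^nd_j=\sum_{d=0}^{n-1}z(d)\leq n+9\lambda^3n\sum_{d=1}^{n-1}\frac1d\leq 10\,n\,\lambda^4.$$
In the last step we used that $1+\frac12+\dots+\frac{1}{2^{\lambda}-1}\leq\lambda$.
\end{proof}

\subsection{An indecomposable invariant of large degree}

We finally prove Theorem \ref{indec thm}. The idea is to restrict invariants to the cone over the orbit of a vector whose coordinates are the $n$th roots of unity. Such vectors play a similar role in Springer's theory of regular elements \cite{springer}.

Let $\omega\in\C$ be a primitive $p$th root of unity. Let $Q$ be the commutative graded $\C$--algebra with a generator $y_B$ of degree $|B|$ for each block $B$, and with relations
$$y_{\sigma B}=\omega\,y_B,\qquad y_B^p=y_{B^+}$$
for the blocks $B$ of level less than $r$. The group $W$ acts on $Q$ by permuting the generators. Sending $x_i$ to $y_{\{i\}}$ gives an equivariant surjection $\C[x_1,\dots,x_n]\ra Q$.

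Write $y$ for the generator belonging to the root. For each block $C$ of positive level, choose one child $B(C)$. Then $Q$ is obtained from $\C[y]$ by working down the tree, adjoining a $p$th root $y_{B(C)}$ of $y_C$ for each $C$. So $Q$ is a free $\C[y]$--module on the monomials
$$\prod_Cy_{B(C)}^{a_C},\qquad 0\leq a_C<p.$$
There are $|W|$ of these. The one of top degree, $\Delta=\prod_Cy_{B(C)}^{p-1}$, has degree
$$\sum_{\ell=1}^rp^{r-\ell}(p-1)p^{\ell-1}=(p-1)rp^{r-1}.$$
An element $g\in W$ sends $B(C)$ to some child of $gC$. Thus $g\Delta=\chi(g)\Delta$ for a character $\chi:W\ra\langle\omega\rangle$.

\begin{lem} \label{isotypic lem} The character $\chi$ is nontrivial, $Q^W=\C[y]$, and the $\chi$--isotypic part of $Q$ is $\C[y]\Delta$.
\end{lem}

\begin{proof} The defining equations of $Q$ have exactly $|W|$ solutions with $y=1$, as there are $p$ choices for each $y_{B(C)}$. So $Q/(y-1)$ is the ring of functions on this set of solutions. In any such solution the children of a block receive distinct values. Hence an element of $W$ fixing a solution fixes every block, by induction down the tree. Thus $W$ acts freely, and $Q/(y-1)$ is the regular representation.

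Choose a graded $W$--stable complement $H$ to $yQ$ in $Q$ which contains $1$ and $\Delta$. Then $Q=\C[y]\otimes H$, and so $H\simeq Q/(y-1)$. Each one dimensional character therefore occurs exactly once in $H$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indec thm}] Let $W$ act on the disjoint union of the $n$ leaves and the $p$ cosets of $\ker\chi$, and let $S$ be the complex polynomial ring on these $n+p$ letters. The permutation representation on the cosets has $\chi^{-1}$ as a quotient. So there is an equivariant graded surjection $S\ra Q[t]$, where $t$ has degree $1$ and character $\chi^{-1}$. As we are in characteristic $0$, the map $S^W\ra Q[t]^W$ is also onto.

Grade $Q[t]^W$ by powers of $t$. By Lemma \ref{isotypic lem}, the part of degree $0$ is $\C[y]$, and the part of degree $1$ is the free $\C[y]$--module on $\Delta t$. So the decomposable elements that are linear in $t$ are the elements of $y\,\C[y]\,\Delta t$, and $\Delta t$ is indecomposable. Any homogeneous lift of $\Delta t$ to $S^W$ is then indecomposable, and it has degree $(p-1)rp^{r-1}+1$.
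\end{proof}

\end{document}
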